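\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Bir{\mathsf{Bir}}
\def\Cr{\mathsf{Cr}}
\def\Aff{\mathsf{Aff}}
\def\PGL{\mathsf{PGL}}
\def\GL{\mathsf{GL}}
\def\SL{\mathsf{SL}}
\def\id{\mathsf{id}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\step}[1]{\par\medskip\noindent{\sl #1}}

\begin{document}

\title[Actions of the Cremona group]{Up to dimension four, every action of the
\textsc{Cremona} group comes from the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
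We classify the abstract homomorphisms from the plane \textsc{Cremona} group to
the group of birational transformations of a variety of dimension at most four.
In any dimension, we show that a non-trivial action is semi-conjugate to the
standard one, up to a field embedding, either on the variety or on an invariant
divisor.
\end{abstract}

\maketitle

\noindent Let $k$ and $K$ be algebraically closed fields of characteristic zero.
In an affine chart, a birational transformation of $\P^2_k$ is a pair of rational
functions that generate the field $k(x,y)$. These transformations form the
\textsc{Cremona} group $\Cr(k)$.

\begin{thm}[Noether--Castelnuovo, see \cite{AC}]\label{noether}
The group $\PGL_3(k)$ and the involution $\sigma=(1/x,1/y)$ generate $\Cr(k)$.
\end{thm}

\noindent A field embedding $\lambda\colon k\to K$, applied to coefficients, gives
a homomorphism $f\mapsto\lambda(f)$ from $\Cr(k)$ to $\Cr(K)$. \textsc{D\'eserti}
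\cite{De} proved that every non-trivial endomorphism of $\Cr(\C)$ is conjugate to
such a homomorphism, so that $\Cr(\C)$ is Hopfian. We replace the target by
$\Bir(X)$, where $X$ is an irreducible variety over $K$.

Over $\C$ the following is known. \textsc{Cantat} \cite{Ca} determined the
homomorphisms from $\PGL_{n+1}(\C)$ to $\Bir(X)$ for $\dim X\le n$.
\textsc{Urech} \cite{Ur1} classified the actions of $\Cr(\C)$ on threefolds,
\emph{assuming that $\PGL_3(\C)$ acts algebraically}, and gave examples on
fourfolds. \textsc{Gizatullin} \cite{Gi} extended the action of $\PGL_3(\C)$ on the
space $\P^5$ of conics to $\Cr(\C)$. We make no assumption of algebraicity or
continuity.

The group $\Cr(K)$, hence also $\Cr(k)$ through any embedding $k\to K$, acts
birationally on the following varieties.
\begin{itemize}
\item[(a)] The product $\A^2\times Y$, where $Y$ carries an algebraic action of
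$\GL_2(K)$, by $(p,q)\mapsto(f(p),df_p\cdot q)$.
\item[(b$_1$)] The variety of $2$-jets $(x,y,y',y'')$ of smooth plane curves.
\item[(b$_2$)] The variety of pairs $(p,\eta)$, where $\eta$ is a linear form on
$T_p\A^2$, by
$$(p,\eta)\mapsto\big(f(p),\,(\eta-d_p\log\Jac f)\circ df_p^{-1}\big).$$
\item[(b$_3$)] The variety of triples $(p,\ell,\eta)$, where $\ell$ is a line of
$T_p\A^2$ and $\eta$ a linear form on $\ell$, by the same formula and
$\ell\mapsto df_p(\ell)$.
\item[(c)] The symmetric square $\Sym^2\P^2$.
\end{itemize}
Two more constructions use a ring homomorphism $\lambda\colon k\to A$, where $A$ is
one of the algebras $K\times K$ and $K[\eps]$, $\eps^2=0$.
\begin{itemize}
\item[(d)] The space $A^2\simeq K^4$, on which $f$ acts by $\lambda(f)$.
\item[(e)] For $A=K[\eps]$, the variety of pairs $(p+\eps v,\ell)$, where $\ell$ is
a line of $T_p\A^2$ and $v$ is taken modulo $\ell$, with the action induced by (d).
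\end{itemize}

\begin{thm}\label{four}
Let $\varphi\colon\Cr(k)\to\Bir(X)$ be a non-trivial homomorphism, with
$\dim X\le4$. Then $\varphi$ is birationally conjugate to one of the actions
{\rm(a)--(e)}. If $\dim X\le 3$, it is of type {\rm(a)}.
\end{thm}

\noindent For a surface, $Y$ is a point and we recover \textsc{D\'eserti}'s theorem.
The bound $4$ is optimal in the following sense.

\begin{cor}\label{sharp}
In dimension at most $4$, the only non-trivial action with no equivariant rational
map to the plane is {\rm(c)}. In dimension $5$, there is a non-trivial action of
$\Cr(\C)$ with no equivariant rational map to any $\Sym^j\P^2$, $j\ge1$.
\end{cor}

\noindent Here the group may act on the plane through any field embedding. We do
not classify the actions in dimension $\ge5$. However, the proof of
Theorem~\ref{four} starts from an extension of \textsc{D\'eserti}'s formula that
holds in every dimension.

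\begin{thm}\label{all}
Let $\varphi\colon\Cr(k)\to\Bir(X)$ be a non-trivial homomorphism. After replacing
$X$ by a birational model, there exist a field embedding $\lambda\colon k\to K$, a
subvariety $Z$ which is either $X$ or a prime divisor, and a dominant rational map
$\psi\colon Z\dashrightarrow\P^2_K$ with the following property. For every $f$ in
$\Cr(k)$, the map $\varphi(f)$ induces a birational transformation of $Z$, and
$$\psi\circ\varphi(f)_{|Z}=\lambda(f)\circ\psi.$$
In particular $\varphi$ is injective. Moreover $X$ is birational to the product of
$\P^2$ and a variety.
\end{thm}

\noindent By Corollary~\ref{sharp}, one cannot always take $Z=X$.

Put $L=K(X)$ and $n=\dim X$. Families of birational transformations are understood
in the usual sense (see \cite[\S2.1]{Ur1}). Products and inverses of families are
families, and two families that agree on a dense set of parameters are equal; the
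words ``by density'' refer to this fact. Call $g\in\Bir(X)$ \emph{unipotent} if $L$
is the fraction field of the algebra of functions killed by a power of $g^*-1$.
Then $\log g^*$ extends to a derivation $\log g$ of $L$, whose flow $g^s$, $s\in K$,
is a family. The following statement replaces the rigidity of $\SL_3(\Z)$ used in
\cite{De}.

\begin{pro}\label{unip}
For every homomorphism $\varphi\colon\Cr(k)\to\Bir(X)$, the image of $u=(x+1,y)$ is
unipotent.
\end{pro}

\noindent We use three known results.
\begin{itemize}
\item \textsc{Siu}'s inequality \cite[Theorem 2.2.15]{La}: if $H,H'$ are nef classes
on a projective $n$-fold and $H^n>0$, then $n\frac{H^{n-1}\cdot H'}{H^n}H-H'$ is
pseudo-effective.
\item The theorem of \textsc{Cantat} and \textsc{Cornulier} \cite[Theorem A]{CC1}: a
subgroup of $\Bir(X)$ with Property (T) acts by isomorphisms in codimension one on
a dense open subset of a projective model of $X$. By normalization and resolution,
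the model can be taken smooth.
\item The theorems of \textsc{Weil} and \textsc{Rosenlicht} \cite{Ro}: a rational
action of a connected algebraic group is regular on some model and has a rational
quotient. The quotient map has a rational section if the group is linear and
solvable.
\end{itemize}
Several ideas are also borrowed. The distortion of $u$ comes from \cite{CC2}, the
use of \textsc{Siu}'s inequality to bound degrees from \cite{Da}, and the count of
sections from the argument of \cite{Ur2} for polynomial automorphisms. Degenerating
a transformation to its differential by homotheties is the method of \cite{Bl,BZ}.

\begin{proof}[{\sl Proof of Proposition \ref{unip}}]
We may assume that $\varphi$ is non-trivial. As observed in \cite{De}, there is a
linear $h$ with $(h\sigma)^3=\id$. So, by Theorem~\ref{noether}, a homomorphism
defined on $\Cr(k)$ is trivial unless it is injective on the simple group
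$\PGL_3(k)$.

\step{1. Choice of a model.} Let $K_1\subset L$ be the field of invariants of
$\Cr(k)$. The algebraic closure of $K_1$ in $L$ is finite over $K_1$, so $\Cr(k)$
acts trivially on it, and it equals $K_1$. Thus $L\otimes_{K_1}\overline{K_1}$ is a
field, whose invariants are $\overline{K_1}$. The kernels of the powers of $g^*-1$
commute with this algebraic extension of scalars, so unipotence can be checked
after it. Hence we may assume that $K_1=K$.

The automorphism group of the \textsc{Albanese} variety of $X$ is an extension of a
residually finite group by an abelian group, so it does not contain $\PGL_3(k)$.
The \textsc{Albanese} map is therefore invariant, hence constant. So every smooth
projective model of $X$ has a finitely generated \textsc{Picard} group.

The group $\Gamma=\SL_3(\Z[1/2])\subset\PGL_3(k)$ has Property (T)
\cite[\S1.7]{BHV}. We take $X$ smooth and projective, with $\Gamma$ acting by
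isomorphisms in codimension one on a dense open set $U$. Let $B$ be the sum of the
prime divisors in $X\smallsetminus U$. Fix a very ample divisor $H$ and put
$\deg g=g^*H\cdot H^{n-1}$, computed on a resolution of $g$. \textsc{Siu}'s
inequality gives $\deg(gg')\le n\deg g\,\deg g'$.

\step{2. We have $\deg\varphi(u^N)=N^{o(1)}$.} Let $g_1,\dots,g_m$ be commuting
elements of $\Bir(X)$, and put $H_j=g_j^*H$ on a common resolution. Choose indices
$i_1,\dots,i_n$, not necessarily distinct, that maximize
$\mu=H_{i_1}\cdots H_{i_n}$. The sum $S=\sum_lH_{i_l}$ satisfies $S^n\ge\mu>0$ and
$H_j\cdot S^{n-1}\le n^{n-1}\mu$. So $n^nS-H_j$ is pseudo-effective for every $j$.
Pulling back by any $g\in\Bir(X)$ and intersecting with $H^{n-1}$, we get
$\deg(g_jg)\le n^{n+1}\max_l\deg(g_{i_l}g)$. Since the $g_j$ commute, we can replace
them one at a time:
\begin{equation}\label{helly}
\deg(g_1\cdots g_m)\le n^{(n+1)m}\max_{a_l\ge0,\ \sum a_l=m}
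\deg\big(g_{i_1}^{a_1}\cdots g_{i_n}^{a_n}\big).
\end{equation}

Fix an integer $\beta\ge2$, and consider the group generated by $u$,
$d=(\beta x,y)$ and $(x^2y,xy)$. The last element acts on the lattice
$\{(\beta^ix,\beta^jy)\}$ by a hyperbolic matrix, so $d^i$ has word length
$O(\log i)$. Since $dud^{-1}=u^\beta$, the length of $u^j$ is $O(\log j)$. Hence,
for $0\le i<m$ and $0\le j\le\beta m$, the image of $u^{j\beta^i}=d^iu^jd^{-i}$ has
degree bounded by a polynomial in $m$.

Write $N=\sum_{i<m}j_i\beta^i$ in base $\beta$, and apply \eqref{helly} to the
elements $\varphi(u^{j_i\beta^i})$. We obtain
$$\limsup_{N\to\infty}\frac{\log\deg\varphi(u^N)}{\log N}\le
\frac{(n+1)\log n}{\log\beta},$$
and $\beta$ is arbitrary.

\step{3. Line bundles and units on $U$.} An automorphism of a lattice that is
conjugate to its square has finite order. Indeed its eigenvalues are roots of
unity, and the logarithm of a unipotent power is conjugate over $\Z$ to its double,
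hence zero. Now $u$ is the elementary matrix $e_{13}(1)$, and each $e_{ij}(1)$ is
conjugate to its square in $\Gamma$. So, for some $l\ge1$, all the $e_{ij}(l)$ act
trivially on the finitely generated abelian groups $\Pic U$ and
$\mathcal O(U)^*/K^*$. The commutator $e_{13}(l^2)$ then acts trivially on
$\mathcal O(U)^*$.

The kernel of the action of $\Gamma$ on $\Pic U$ and $\mathcal O(U)^*$ is normal, so
it contains all the groups $e_{ij}(l^2\Z[1/2])$. Let $t>1$ be a power of $2$ that is
congruent to $1$ modulo $l^2\Z[1/2]$. The kernel contains
$\diag(t,1,t^{-1})=w(t)w(1)^{-1}$, where $w(t)=e_{13}(t)e_{31}(-1/t)e_{13}(t)$.

Let $K_2$ be the algebraic closure in $L$ of the field generated by
$\mathcal O(U)^*$; it is finite over that field. Taking powers of $\varphi(u)$ and
$\varphi(\diag(t,1,t^{-1}))$, we find a positive power $g$ of $\varphi(u)$ and an
element $\gamma$ that act trivially on $K_2$ and $\Pic U$, and satisfy
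$\gamma g\gamma^{-1}=g^e$ with $e$ even.

\step{4. Linearization.} On $U$ we have $g^*H=H+\dv\omega$ for some $\omega\in L^*$.
Consider the $K_2$-linear operator $\Theta(s)=\omega\cdot(s\circ g)$ on $L$. Let
$s\in H^0(X,H)\subset L$ be non-zero. On $U$, the divisor $\dv\Theta^j(s)+H$
coincides with the effective divisor $D_j=(g^j)^*(\dv s+H)$, of degree $\deg g^j$.
Their difference is supported on $B$ and has class $H-D_j$.

The pseudo-effective classes of degree one form a compact set, so $H-D_j$ has size
$O(\deg g^j)$ in the finitely generated group $\Pic X$. It is therefore represented
by a divisor supported on $B$ with coefficients $O(\deg g^j)$. Hence there are units
$\omega_j\in\mathcal O(U)^*$ and an integer $C$ such that
$$\Theta^j(s)/\omega_j\in H^0\big(X,\,H+C\deg(g^j)B\big)\qquad\text{for all }j\ge0.$$
By Step 2, these functions, for $j\le N$, lie in a $K$-vector space of dimension
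$N^{o(1)}$. So the $\Theta^j(s)$ are linearly dependent over $K_2$. It follows that
$H^0(X,H)$ is contained in a finite-dimensional $\Theta$-stable $K_2$-subspace $W$
of $L$.

Extend scalars from $K_2$ to $\overline{K_2}$, as in Step 1. The space $W$ maps our
variety birationally onto a subvariety of a projective space on which $g$ acts
linearly. Let $G$ be the \textsc{Zariski} closure of $\langle g\rangle$ in the
projective linear group. By density $\gamma g'\gamma^{-1}=g'^e$ for all $g'\in G$.
So $G$ has no element of order $2$, and contains no non-trivial torus. Thus a
positive power of $g$ is given by a unipotent matrix, and is unipotent. Finally $u$
is conjugate to each of its positive powers.
\end{proof}

\begin{proof}[{\sl Proof of Theorem \ref{all}}]
Write $\tau_p$ for the translation by $p\in k^2$, and $\delta_t=(tx,ty)$.

\step{1. Translations and homotheties.} By Proposition~\ref{unip} we may put
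$\xi(p)=\log\varphi(\tau_p)$. By density the flows of these derivations commute, and
$\xi$ is additive. Choose $p_1,\dots,p_r$ such that the $\xi(p_i)$ form a basis of
the $L$-span of $\xi(k^2)$. Their flows define an action of $K^r$ whose generic
stabilizer is finite, hence trivial. So $L=F(z_1,\dots,z_r)$, where $F$ is the field
of invariants and $\xi(p_i)=\partial/\partial z_i$. Write
$\xi(p)=\sum c_i(p)\xi(p_i)$. The derivations commute, so $c_i(p)\in F$. Thus
$\varphi(\tau_p)$ fixes $F$ and sends $z=(z_1,\dots,z_r)$ to $z+c(p)$.

In $\PGL_3$, the map $\delta_{t^3}$ is a product of elementary matrices with entries
$\pm1,\pm t^{\pm1}$. The same holds for $\delta_{t^2}$ in
$\PGL_2\times\PGL_2\subset\Cr$. The groups of elementary matrices involved are
conjugate to groups of translations. As $\delta_t=\delta_{t^3}\delta_{t^2}^{-1}$, we
get a family $\Delta_t$, $t\in K^*$, equal to $\varphi(\delta_t)$ for $t\in\Q^*$. By
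density it is an action of $K^*$, it commutes with $\varphi(\GL_2(k))$, and
$\Delta_t\varphi(\tau_p)^s\Delta_t^{-1}=\varphi(\tau_p)^{ts}$. So $\Delta_t$
preserves $F$, it fixes the $c_i(p)$, and $z_i\circ\Delta_t-tz_i\in F(t)$.

Say that $h$ has \emph{weight} $j$ if $h\circ\Delta_t=t^jh$. For any $h$, the
coefficient of $t^j$ in the \textsc{Laurent} expansion of $h\circ\Delta_t$ at $t=0$
has weight $j$. So, after adding an element of $F$ to each $z_i$, we may assume that
$z_1,\dots,z_r$ have weight $1$. Let $F_0\subset F$ be the subfield of elements of
weight $0$. There are two possibilities.
\begin{itemize}
\item $F=F_0$. We then put $m=0$ and $Z=X$.
\item $F=F_0(z_0)$, with $z_0$ of weight $m\ge1$. We then choose a model of $X$ that
is a product with an affine space of coordinates $z_0,\dots,z_r$, and put
$Z=\{z_0=0\}$.
\end{itemize}
In both cases $K(Z)=F_0(z)$. Let $v$ be the order of vanishing along $Z$; it is the
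trivial valuation if $Z=X$.

\step{2. The embedding $\lambda$ and the map $\psi$.} Put $R=k\otimes_\Q F$. The map
$c$ extends to an $F$-linear surjection $R^2\to F^r$; let $I$ be its kernel. For
$\gamma\in k^*$, the map $(x,y+\gamma x^2)$ is conjugate to a translation, so its
image has a logarithm $\zeta$. Its double commutator with $\tau_p$ and $\tau_{p'}$
is the translation by $p''=(0,2\gamma\,x(p)x(p'))$. Apply this to integer powers of
the three maps, extend by density and differentiate. We get
$[\xi(p),[\xi(p'),\zeta]]=\xi(p'')$, that is,
$$c_i(p'')=\xi(p)\xi(p')\zeta z_i-\xi(p)\zeta\xi(p')z_i-\xi(p')\zeta\xi(p)z_i.$$

Let $\rho=\sum p\otimes\alpha_p$ and $\rho'=\sum p'\otimes\alpha'_{p'}$ be elements
of $I$. Multiply the last identity by $\alpha_p\alpha'_{p'}$ and sum. The three terms
on the right vanish, because $\sum\alpha_p\xi(p)=\sum\alpha'_{p'}\xi(p')=0$. So
$(0,\gamma\rho_1\rho_1')\in I$, where $\rho_1,\rho_1'$ are the first coordinates. If
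$J_i\subset R$ is the ideal generated by the $i$-th coordinates of the elements of
$I$, this and the symmetric argument give
\begin{equation}\label{square}
0\times(J_1J_1)\subset I,\qquad (J_2J_2)\times0\subset I.
\end{equation}

The ideal $J_1$ has finite codimension over $F$, and it is proper because
$\xi(0,1)\ne0$. Let $\mathfrak m$ be a maximal ideal containing it. The field
$R/\mathfrak m$ is finitely generated over $K$, and the elements of the image of $k$
have roots of all orders in it, so they lie in $K$. This defines
$\lambda\colon k\to K$. Since $p\otimes1-\sum p_i\otimes c_i(p)\in I$, we have
$\lambda(x(p))=\sum c_i(p)\lambda(x(p_i))$.

So $a=\sum\lambda(x(p_i))z_i$ satisfies $\xi(p)a=\lambda(x(p))$. The function
$a'=a\circ\varphi((y,x))$ then satisfies $\xi(p)a'=\lambda(y(p))$, whence
$\lambda(y(p))=\sum c_i(p)\lambda(y(p_i))$. Therefore the linear map
$$\psi(z)=(a,b)=\sum z_i\lambda(p_i)\qquad\text{satisfies}\qquad
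\psi(c(p))=\lambda(p)\quad\text{for all }p\in k^2.$$
It is surjective. So $r\ge2$, and $X$ is birational to a product with $\P^2$.

\step{3. Large sets.} Let $\rho^1,\dots,\rho^e$ span $R$ modulo $J_1$. The elements
$\rho\in J_1$ such that $(0,\rho\rho^j)\in I$ for all $j$ form a subspace of finite
codimension. By \eqref{square} they satisfy $0\times\rho R\subset I$. Together with
the symmetric argument, this gives an ideal $J$ of finite codimension with
$J\times J\subset I$. Put $\bar R=R/J$, and let $\bar p$ be the image of $p\in k^2$
in $\bar R^2$. Then $c(p)$ is an $F$-linear function of $\bar p$.

Call a subset of $k^2$ \emph{large} if it contains $\{p\mid P(\bar p)\neq0\}$ for
some non-zero polynomial $P$ on the $F$-vector space $\bar R^2$. The points $\bar p$
form a subgroup that spans $\bar R^2$, so they are \textsc{Zariski} dense. Hence
large sets are non-empty, and they are stable under finite intersections. A
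non-empty \textsc{Zariski} open set $\{Q\ne0\}$ is large: take for $P$ the norm of
$Q(\bar p)$.

The preimage of a large set under $f\in\Cr(k)$ is large. Indeed, wherever the
denominators of $f$ do not vanish, $P(\overline{f(p)})$ is a polynomial in $\bar p$
divided by powers of their norms. This polynomial is non-zero, because the image of
$f$ contains a \textsc{Zariski} open set.

For $h\in L^*$, viewed as a rational function over $F_0$, put
$$h_{p,t}=h\circ\varphi(\tau_p)\circ\Delta_t=h\big(t^mz_0,\,tz+c(p)\big)\in L(t),$$
where $z_0$ is omitted if $m=0$. A non-zero element of $F_0[z]$ does not vanish at
$c(p)$ for $p$ in a large set. Apply this to the lowest coefficients in $z_0$ of the
numerator and the denominator of $h$. For $p$ in a large set we get
\begin{equation}\label{generic}
\mathrm{ord}_{t=0}\,h_{p,t}=m\,v(h),\qquad\text{and}\qquad
h_{p,0}=h_{|Z}(c(p))\ \text{ if }v(h)\ge0.
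\end{equation}

\step{4. Equivariance.} Let $f$ be $\sigma$ or an element of $\PGL_3(k)$. For $p$ in
a \textsc{Zariski} open set we have $\tau_{f(p)}^{-1}f\tau_p=df_p\circ q$, where $q$
is of the form
$$\Big(\frac{x}{1+\alpha x},\frac{y}{1+\beta y}\Big)\qquad\text{or}\qquad
\Big(\frac{x}{1+\alpha x+\beta y},\frac{y}{1+\alpha x+\beta y}\Big).$$
The map $q$ is conjugate to a translation, and $\delta_t^{-1}q\delta_t=q^t$ for every
non-zero integer $t$. By density
$$\varphi(f)\varphi(\tau_p)\Delta_t=\varphi(\tau_{f(p)})\Delta_tG_t,
\qquad\text{where }G_t=\varphi(df_p)\varphi(q)^t.$$
Hence $(h\circ\varphi(f))_{p,t}=h_{f(p),t}\circ G_t$.

The family $G_t$ is defined at $t=0$. So composing with it preserves the order at
$t=0$, and acts on the value at $t=0$ by $\varphi(df_p)$. By \eqref{generic} and
Step 3, the map $\varphi(f)$ preserves $v$, and so induces a birational
transformation of $Z$. Moreover, if $v(h)\ge0$, then for $p$ in a large set
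\begin{equation}\label{onZ}
(h\circ\varphi(f))_{|Z}(c(p))=h_{|Z}\big(c(f(p))\big)\circ\varphi(df_p).
\end{equation}
For $h=a,b$, this says that $\psi\circ\varphi(f)_{|Z}$ and $\lambda(f)\circ\psi$ both
take the value $\lambda(f(p))$ at $c(p)$. So they are equal. We conclude by
Theorem~\ref{noether}.
\end{proof}

\begin{proof}[{\sl Proof of Theorem \ref{four}}]
We keep the notation of the previous proof, and write $\Aff$ for the affine group of
the plane. We have $2\le r\le n\le4$, and $F$ has transcendence degree $n-r$.

\step{1. Suppose that $r\ge3$.} Let $M=R^2/I$ be the $F$-span of $\xi(k^2)$. The
group $\GL_2(k)$ acts semilinearly on $M$, by $g\cdot\xi(p)=\xi(gp)$.

If $\SL_2(k)$ fixes all the $c_i(p)$, then $r$ is even. Indeed it then acts linearly
on the $r$-dimensional span of $\xi(k^2)$ over the field that they generate. This
space is the direct sum of the spans of $\xi(k\times0)$ and $\xi(0\times k)$, which
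are eigenspaces of $(2x,y/2)$ and are exchanged by $(y,-x)$.

So $n=4$, and there are two cases. Either $r=4$ and $F=K$. Or $r=3$, some $c_i(p)$ is
non-constant, and $F$ is the function field of a smooth projective curve $C$ on which
$\SL_2(k)$ acts non-trivially. In the second case $C\simeq\P^1$, and the image of
$\SL_2(k)$ has trivial centralizer in $\PGL_2(K)$. In both cases $m=0$, and the
homotheties $\delta_\alpha$, $\alpha\in k^*$, act trivially on $F$. Hence $I$ is an
$R$-submodule of $R^2$.

The $F$-span of $z_1,\dots,z_r$ consists of the functions $h$ of weight $1$ with
$\xi(p)h\in F$ for all $p$, so it is canonically dual to $M$. As an $\Aff$-variety,
$X$ is thus the total space of $M$, with $\tau_p$ acting by addition of $\xi(p)$.
Since $Z=X$, formula \eqref{onZ} shows that $\varphi$ is determined by its
restriction to $\Aff$. So it suffices to identify $M$.

\step{1.a.} If $r=4$, the submodule $I$ is stable under the $R$-linear action of
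$\GL_2(k)$. So it is the product of an ideal with itself, and $M=A^2$ for a quotient
$A$ of $R$ of dimension $2$. This is case (d).

\step{1.b.} If $r=3$, let $M_0$ be the kernel of $\psi\colon M\to F^2$. The field $k$
acts on the line $M_0$ through an embedding $\lambda'\colon k\to F$. If
$\lambda'\ne\lambda$, then $M=F^2\oplus M_0$ as an $R$-module, so the image of $I$
under $\lambda'\otimes1\colon R^2\to F^2$ is a line. But by \eqref{square} this image
is $0$ or $F^2$. Hence $\lambda'=\lambda$.

Each operator $\alpha-\lambda(\alpha)$, $\alpha\in k$, therefore induces a linear map
$\eps_\alpha\colon F^2\to M_0$ that commutes with $\GL_2(k)$. These maps are not all
zero, since two elements generate $M$ over $R$. The kernel of a non-zero
$\eps_\alpha$ is an invariant line $\ell\subset F^2$, that is, an equivariant map
$C\to\P^1$. As $\GL_2(k)$ has no finite orbit in $\P^1$, such a map is non-constant
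and unramified, hence an isomorphism. It is unique, because the centralizer is
trivial.

So all the non-zero $\eps_\alpha$ have the same kernel $\ell$. If $\eps$ is one of
them, then $\eps_\alpha=d(\alpha)\eps$, where $d(\alpha)\in F$ is invariant, hence
constant. Thus $k$ acts on $M$ through the ring homomorphism
$\lambda+\eps d\colon k\to K[\eps]$, and $M=F[\eps]^2/\eps\ell$. This is case (e).

\step{2. Suppose that $r=2$.} Then $L=F(a,b)$ and
$\xi(p)=\lambda(x(p))\partial_a+\lambda(y(p))\partial_b$.

\step{2.a. The action is algebraic.} We have
$\varphi(e_{ij}(\alpha))=\varphi(e_{ij}(1))^{\lambda(\alpha)}$. Put
$\Phi(\sigma)=\varphi(\sigma)$ and $\Phi(e_{ij}(s))=\varphi(e_{ij}(1))^s$ for
$s\in K$. Consider a word in $\sigma$ and elementary matrices with entries
$s_1,\dots,s_N$. The parameters for which it is trivial in $\Cr(K)$ form a closed set
defined over $\Q$, in which the points with coordinates in
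$\overline\Q\subset\lambda(k)$ are dense. By density the corresponding word in
$\Bir(X)$ is trivial on the whole set.

So $\Phi$ extends to $\Cr(K)$, and $\varphi=\Phi\circ\lambda$. We may now assume that
$k=K$ and $\varphi=\Phi$. Such words parametrize the big cells of $\PGL_3$ and of
$\PGL_2\times\PGL_2$, because $(tx,y)$ and $(x,ty)$ are conjugate to $\delta_t$ by
monomial maps. So these two groups act algebraically. A vector field $\theta$ in the
Lie algebra of either group gives a vector field $\widehat\theta$ on $X$, and brackets
are preserved within each of the two Lie algebras.

\step{2.b. Relations between vector fields.} Put
$$e_+=x\partial_y,\quad e_-=y\partial_x,\quad\theta_1=x^2\partial_x,\quad
\theta_2=y^2\partial_y,\quad\pi_1=\theta_1+xy\partial_y,\quad
\pi_2=\theta_2+xy\partial_x.$$
The map $\mu_s=(x,(1+sx)y)$ is the composition of the flows of $\pi_1$ and
$-\theta_1$. So $\varphi(\mu_s)$ is a family, with derivative
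$\widehat\pi_1-\widehat\theta_1$ at $s=0$. Let $g_s=(x,y+sx)$ and
$h_t=(x,y/(1+ty))$. One checks that
$$h_tg_s=\mu_{st}^{-1}\,g_sh_t\,\mu_{st}^{-1},$$
and that $\mu_tg_s\mu_t^{-1}$ commutes with $g_{s'}$. Apply $\varphi$ and
differentiate. Since $[e_+,\pi_1]=0$, we get
\begin{equation}\label{rel1}
[\widehat e_+,\widehat\theta_2]=2(\widehat\pi_1-\widehat\theta_1),\qquad
[\widehat e_+,[\widehat e_+,\widehat\theta_1]]=0.
\end{equation}
By symmetry $[\widehat e_-,\widehat\theta_1]=2(\widehat\pi_2-\widehat\theta_2)$. We
also have $[e_+,\pi_2]=\pi_1$ and $[e_+,e_-]=x\partial_x-y\partial_y$. The
\textsc{Jacobi} identity now gives
\begin{equation}\label{rel2}
3\widehat\theta_1=2\widehat\pi_1+[\widehat e_-,[\widehat e_+,\widehat\theta_1]].
\end{equation}
The group $\Aff$ and the flows of $\pi_1$ and $\theta_1$ generate $\Cr(K)$. By
\eqref{rel2}, \emph{$\varphi$ is determined by its restriction to $\Aff$ and by
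$\widehat\theta_1$}.

\step{2.c. The action of $\Aff$.} Let $Y$ be a $\GL_2$-variety with function field
$F$. If $m\ge1$, then $F_0$ has transcendence degree at most $1$, and $Y$ is of one
of two types.
\begin{itemize}
\item[(I)] $\SL_2$ acts trivially on $F_0$. Being perfect, it also fixes $z_0$. So
$m$ is even, and $\GL_2$ fixes $F_0$ and multiplies $z_0$ by $\det^{m/2}$.
\item[(II)] $F_0=K(\P^1)$, with the standard action. Then $Y$ has an open orbit
$\GL_2/S$, where $S$ is the kernel of a character of a \textsc{Borel} subgroup.
\end{itemize}

We claim that $(a,b)$ can be chosen $\Aff$-equivariant. For $g\in\GL_2$, the
components of $\psi\circ\varphi(g)-g\circ\psi$ lie in $F$ and have weight $1$. They
vanish if $m\neq1$.

If $m=1$, then $Y$ is of type (II), and $\Aff$ has an open orbit in the fourfold $X$.
The stabilizer $\widetilde S$ of a suitable point maps isomorphically onto $S$, and
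its unipotent radical is generated by a field
$\theta=e_++\alpha\partial_x+\beta\partial_y$. On a model where $\PGL_3$ acts
regularly, the isotropy algebra $\mathfrak h\subset\mathfrak{sl}_3$ of this point has
dimension $4$ and does not contain $\partial_y$.

Assume that $\alpha\ne0$. Then $\theta$ is regular nilpotent. So
$\mathrm{ad}\,\theta$ has two \textsc{Jordan} blocks on $\mathfrak{sl}_3$, of sizes
$3$ and $5$, with kernels $K\theta$ and $K\partial_y$ respectively. On $\mathfrak h$
its kernel is $K\theta$, so it has a single block there. This puts $\theta$ in the
image of $(\mathrm{ad}\,\theta)^3$, which is impossible. Hence $\alpha=0$. The
diagonalizable quotient of $\widetilde S$ then acts on the affine line
$\{\theta=0\}\subset\A^2$, and fixes a point of it. This point defines an equivariant
map from the open orbit to $\A^2$, which we take as $(a,b)$. The claim is proved.

Thus $X=\A^2\times Y$ birationally, and $\varphi$ agrees on $\Aff$ with the action
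$\varphi_0$ of type (a).

\step{2.d. Comparison with $\varphi_0$.} For $\theta=\theta_i$ or $\pi_i$, let
$D\theta$ be the difference between the fields $\widehat\theta$ given by $\varphi$ and
by $\varphi_0$. By 2.b, we have $\varphi=\varphi_0$ if $D\theta_1=0$. From now on
assume that $D\theta_1\ne0$.

Say that a function or a vector field has \emph{biweight} $(i,j)$ if it is an
eigenvector of $\widehat{x\partial_x}$ and $\widehat{y\partial_y}$ with eigenvalues
$i$ and $j$. The fields $D\theta_1$ and $D\pi_1$ have biweight $(1,0)$. They commute
with $\partial_a$ and $\partial_b$, because the brackets of $\theta_1,\pi_1$ with
$\partial_x,\partial_y$ are linear fields. So each of them is the sum of a vector
field of weight $1$ on $Y$ and a combination of $\partial_a,\partial_b$ whose
coefficients lie in $F$ and have weight $2$. The first part vanishes unless $m=1$,
and the second unless $m\in\{1,2\}$. Hence $m\in\{1,2\}$.

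Let $m=2$, and write $D\theta_1=v_1\partial_a+v_2\partial_b$ and
$D\theta_2=v'_1\partial_a+v'_2\partial_b$. On $F$ we have
$\widehat\theta_1=2a\,\widehat{x\partial_x}$ and
$\widehat\theta_2=2b\,\widehat{y\partial_y}$. So the relation
$[\widehat\theta_1,\widehat\theta_2]=0$ gives
$$v_2\,\widehat{y\partial_y}=v_1'\,\widehat{x\partial_x}\qquad\text{on }F.$$
In type (I), the function $v_1$ has biweight $(2,0)$, so it vanishes. The symmetry
$(y,x)$ has determinant $-1$, so $v_1'=-v_2$. As
$\widehat{x\partial_x}=\widehat{y\partial_y}\ne0$ on $F$, we get $D\theta_1=0$, which
we have excluded. In type (II) the two fields are independent on $F$, so
\begin{equation}\label{v2}
v_2=0\qquad\text{if }m=2.
\end{equation}

We are left with type (II) and $m\in\{1,2\}$; in particular $n=4$. Let $w$ be the
slope coordinate on $\P^1$. Choose $z_0$ invariant under $e_+$ and of biweight
$m(1+\kappa,-\kappa)$, where $m\kappa\in\Z$. The pair $(m,\kappa)$ determines the open
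orbit of $Y$. In the coordinates $(a,b,w,z_0)$ we have
$\widehat e_+=a\partial_b+\partial_w$.

The actions (b$_1$), (b$_2$), (b$_3$) are of this kind, with $m=1$ and
$D\theta_1\ne0$. For them $1/z_0$ is respectively $y''$, $\eta(\partial_y)$ and
$\eta(\partial_x+w\partial_y)$, so that $\kappa$ is $1$, $-1$ and $0$.

\step{2.e. The case $\kappa\ne0$.} Put $\nu=[\widehat e_+,D\theta_1]$; it has biweight
$(2,-1)$. Relations \eqref{rel1} and \eqref{rel2} hold for both $\varphi$ and
$\varphi_0$. So $D\pi_1$ and $\nu$ commute with $\partial_a$, $\partial_b$ and
$\widehat e_+$, and
$$3D\theta_1=2D\pi_1+[\widehat e_-,\nu].$$
The fields that commute with $\partial_a$, $\partial_b$ and $\widehat e_+$ are the
$K(z_0)$-linear combinations of $\partial_{z_0}$, $\partial_w$,
$\partial_a+w\partial_b$ and $\partial_b$. Those of weight $1$ are spanned over $K$ by
the following fields, of which the first two occur only if $m=1$:
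$$\begin{array}{c|c}
\text{field}&\text{biweight}\\ \hline
z_0^2\partial_{z_0}&(1+\kappa,-\kappa)\\
z_0\partial_w&(2+\kappa,-1-\kappa)\\
z_0^{2/m}(\partial_a+w\partial_b)&(1+2\kappa,-2\kappa)\\
z_0^{2/m}\partial_b&(2+2\kappa,-1-2\kappa)
\end{array}$$
One of these biweights must be $(1,0)$ or $(2,-1)$. So $\kappa=\pm1/2$ and $m=2$, or
$\kappa=\pm1$ and $m=1$.

If $\kappa=1/2$, then $D\pi_1=0$ and $\nu$ is proportional to
$\partial_a+w\partial_b$. This direction is $\GL_2$-invariant, so $D\theta_1$ is also
proportional to it. If $\kappa=-1/2$, then $\nu=0$ and $D\theta_1$ is proportional to
$\partial_b$. Both cases contradict \eqref{v2}.

If $\kappa=\pm1$, the pair $(D\pi_1,\nu)$, and hence $D\theta_1$, is determined up to
a non-zero scalar. Rescaling $z_0$ commutes with $\varphi_0$ and changes this scalar
at will. By 2.b, the action $\varphi$ is conjugate to (b$_1$) if $\kappa=1$, and to
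(b$_2$) if $\kappa=-1$.

\step{2.f. The case $\kappa=0$.} Now $Y$ is the standard representation $K^2$ if
$m=1$, and its quotient by $\pm1$ if $m=2$. Let $(s,t)$ be the coordinates of $K^2$.
Since $D\theta_1$ has biweight $(1,0)$, there are constants $\alpha_i,\gamma_i$ with
$$\widehat\theta_1=(a^2+\gamma_1s^2)\partial_a+\gamma_2st\,\partial_b
+(2as+\alpha_1s^2)\partial_s+\alpha_2st\,\partial_t,$$
and $\alpha_1=\alpha_2=0$ if $m=2$. The field $\widehat\theta_2$ is obtained by
exchanging $(a,s)$ and $(b,t)$. Applying $[\widehat\theta_1,\widehat\theta_2]=0$ to $s$
and to $a$ gives
\begin{equation}\label{last}
2\gamma_2=\alpha_2(\alpha_2-\alpha_1),\qquad
2\gamma_1\alpha_2=\gamma_2(\alpha_1+\alpha_2).
\end{equation}

If $\alpha_2=0$, then $\gamma_2=0$. Put $A=K[T]/(T^2-\alpha_1T-\gamma_1)$. Then
$\widehat\theta_1$ is the field induced by $x^2\partial_x$ on the points
$(a+Ts,b+Tt)$ of $A^2$. By 2.b we are in case (d) if $m=1$. If $m=2$, then
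$\gamma_1\ne0$, and $X$ is the variety of unordered pairs
$(a,b)\pm\sqrt{\gamma_1}\,(s,t)$. This is case (c).

If $\alpha_2\ne0$, then $m=1$. Replacing $(a,b)$ by $(a,b)+\beta(s,t)$ preserves the
form of the action of $\Aff$, fixes $\alpha_2$, and changes $\alpha_1$ into
$\alpha_1-2\beta$. So we may assume that $\alpha_1=\alpha_2$. Then
$\gamma_1=\gamma_2=0$ by \eqref{last}, and
$D\theta_1=\alpha_2s(s\partial_s+t\partial_t)$. After rescaling $(s,t)$, this is the
field of (b$_3$), and we conclude by 2.b.
\end{proof}

\begin{proof}[{\sl Proof of Corollary \ref{sharp}}]
Every action of the list other than (c) projects equivariantly to the plane. By
density, a rational map that is equivariant under $\PGL_3(\Q)$ is equivariant under
$\PGL_3(K)$. The stabilizer of an unordered pair of distinct points fixes no point of
the plane, so (c) has no equivariant map to $\P^2$. The stabilizer of a smooth conic
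has no finite orbit in the plane, so \textsc{Gizatullin}'s action on $\P^5$ has no
equivariant map to any $\Sym^j\P^2$.
\end{proof}

\noindent{\bf Remark.} \textsc{Urech} \cite{Ur1} derives from \textsc{Gizatullin}'s
construction two actions on fourfolds, on pairs of points and on pairs of lines. The
first is (c). The second is of type (a), with $Y=\Sym^2\P^1$. The preprint version of
\cite{Ur1} calls it irreducible, but the map sending two lines to their common point
is equivariant. Indeed $\sigma$ sends a symmetric matrix $S$ with kernel
$p=(p_0:p_1:p_2)$ to $\diag(p_i^2)\,S\,\diag(p_i^2)$, whose kernel is $\sigma(p)$.

\end{document}
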